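\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newfont{\cyr}{wncyr10 scaled 1100}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\Qb}{\bar\Q_p}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathscr L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fI}{\mathfrak I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\hf}{\boldsymbol f}
\newcommand{\ran}{r_{\mathrm{an}}}
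\newcommand{\Sha}{\mbox{\cyr{X}}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Exceptions to Greenberg's conjecture]{A uniform bound for the exceptions to\\ Greenberg's conjecture on analytic ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be a prime and let $N$ be prime to $p$. Call a newform of even weight and trivial character \emph{exceptional} if its analytic rank is at least $2$ and either its weight is $2$ or its root number is $+1$. We prove that the exceptional newforms of weight $k$ and level $Np^n$ fall into at most $C$ Galois orbits, where $C$ depends neither on $k$ nor on $n$, and that their Hecke fields have degree at most $C$ over $\Q(\mu_{p^\infty})$. No hypothesis is made on the component at $p$ or on the residual representation. The proof combines an interpolation of Heegner points over the big Hecke algebra with a multiplicity bound for torsion Iwasawa modules that is uniform in weight and level. As an application, we obtain Greenberg's conjecture for Hida families of trivial tame character at odd primes, in all even weights for root number $+1$ and in weight $2$ for root number $-1$.
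\end{abstract}

\subjclass[2020]{11F67 (primary), 11F33, 11G40 (secondary)}
\keywords{Modular forms, analytic ranks, Hida families, Heegner points, Iwasawa algebras, Shafarevich--Tate groups.}

\maketitle

\section{Introduction}

This article is about how often the $L$-function of a modular form vanishes at the centre to a higher order than its functional equation requires. Let $f$ be a newform of even weight $k$ and trivial character, with root number $\varepsilon(f)$, Hecke field $\Q_f$ and analytic rank $\ran(f):=\ord_{s=k/2}L(f,s)$. Greenberg conjectured (\cite{Gre}) that, once the set of primes dividing the level is fixed, $\ran(f)\le1$ with finitely many exceptions. The best known special case concerns the members of a Hida family.

For forms with complex multiplication there are theorems of Greenberg, Rohrlich (\cite{Roh}) and Jia (\cite{Jia}). For a general Hida family, the available results start from one member whose rank is assumed to be minimal. Howard (\cite{How}) propagates rank $0$ from such a member to almost all the others, and rank $1$ to almost all those of weight $2$. Vigni (\cite{Vig}, \cite{Vig2}) propagates algebraic ranks and the finiteness of Shafarevich--Tate groups to higher weights, and also analytic rank $1$ if certain height pairings are non-degenerate. In full spaces of newforms, analytic methods give minimal rank for a positive proportion (see, \emph{e.g.}, \cite{IS}). Very recently, Jin (\cite{Jin}) showed by a $2$-adic argument that $L(f,k/2)\neq0$ for every eigenform of level $1$ and root number $+1$.

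We assume nothing about any particular form, and we let the weight and the power of $p$ in the level vary together. Let us say that $f$ is \emph{exceptional} if
\[ \ran(f)\ge2\qquad\text{and}\qquad\bigl(k=2\ \text{ or }\ \varepsilon(f)=+1\bigr). \]
By results of Shimura (\cite{Shi}) and of Gross--Zagier (\cite[V, (1.3)]{GZ}), the Galois conjugates of an exceptional form are exceptional. Our main result (Theorems \ref{count-thm} and \ref{orbit-thm}) is the following.

\begin{theoremA}
Let $p$ be any prime and let $N\ge1$ be prime to $p$. There is a constant $C=C(N,p)$ such that, for every even $k\ge2$ and every $n\ge0$,
\begin{enumerate}
\item at most $Cp^{n/2}$ newforms of weight $k$ and level dividing $Np^n$ are exceptional;
\item the exceptional newforms of weight $k$ and level $Np^n$ form at most $C$ Galois orbits;
\item each of them satisfies $[\Q_f(\mu_{p^\infty}):\Q(\mu_{p^\infty})]\le C$.
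\end{enumerate}
\end{theoremA}

For comparison, the dimension of $S_k(\Gamma_0(Np^n))$ grows like $kp^n$. In weight $2$, part (2) implies that all but $C$ of the simple factors of the new part of $J_0(Np^n)$ satisfy the rank part of the Birch--Swinnerton-Dyer conjecture and have finite Shafarevich--Tate group (Corollary \ref{bsd-coro}).

A Hida family $\hf$ has only boundedly many members of given weight and character, so part (1) says nothing about it directly. Part (3) does. For an arithmetic prime $\wp$ of even weight, let $f_\wp^\dagger$ be the self-dual twist of the specialization of $\hf$ at $\wp$ (\S\ref{hida-subsec}). Our second result (Theorem \ref{hida-thm}) is

\begin{theoremB}
Let $p$ be odd and let $\hf$ be a $p$-adic Hida family with trivial tame character. Only finitely many of the forms $f^\dagger_\wp$ are exceptional.
\end{theoremB}

This is Greenberg's conjecture for $\hf$ if the root number is $+1$, and its weight $2$ part if the root number is $-1$. It removes the assumption of a member of minimal rank from the theorems of Howard recalled above, and it gives the expected algebraic ranks and finite Shafarevich--Tate groups (Corollary \ref{sha-coro}).

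Two things are not proved here. We say nothing about $L'(f,k/2)$ when $k>2$ and $\varepsilon(f)=-1$, so the hypothesis on heights in \cite{Vig} remains open. Moreover, Theorem A falls short of the finiteness predicted by Greenberg: for exceptional forms of tame level $N$, it only reduces that prediction to the forms satisfying (3).

Let us outline the proof. The self-dual $p$-adic Hecke algebra $\T$ of tame level $N$ acts on a module $M$ of completed modular symbols, which is finitely generated over the Iwasawa algebra of $\PGL_2(\Z_p)$. There are three steps.

First, we bound the multiplicities of locally algebraic representations in a torsion Iwasawa module (Theorem \ref{mult-thm}). For fixed weight the bound is due to Harris (\cite{Har}), and for fixed level to Fu (\cite{Fu}), who built on \cite{Mar} and \cite{AW}. Its use in counting automorphic forms goes back to Calegari--Emerton (\cite{CE}). The uniformity in both parameters, which is the source of the uniformity in Theorem A, appears to be new. It comes from degenerating all the representations to thickenings of a single formal curve that does not lie on a given cone.

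Second, we show that exceptional forms of all weights are zeros of an ideal $\fI\subset\T$ generated by $p$-adic logarithms of Heegner points (Theorem \ref{ideal-thm}). The interpolation follows ideas of Bertolini--Darmon--Prasanna (\cite{BDP}) and Liu--Zhang--Zhang (\cite{LZZ}). Higher weights are reached through an identity in the spirit of Gross--Kohnen--Zagier (\cite{GKZ}), which plays the role of the local sign decomposition of \cite{BKNO}.

Third, we prove that $M/\fI M$ is torsion by adding one prime at a time to the level, a scheme familiar from the work of Newton--Thorne (\cite{NT}). The induction starts from an Eisenstein congruence at $2$ of the type used by Kriz--Li (\cite{KrL}).

Parts (2) and (3) of Theorem A then follow from an observation of Brumer (\cite{Bru}), and Theorem B from a version of Hida's theorem on the growth of Hecke fields (\cite{Hid}).

\subsection{Notation and conventions}

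Newforms are cuspidal and normalized and, unless stated otherwise, have even weight and trivial character. We write $N_f$ for the level of $f$ and $\cN_k(R)$ for the set of newforms of weight $k$ and level dividing $R$, and we put $\cN_k(Np^\infty):=\bigcup_n\cN_k(Np^n)$. If $g$ has weight $2$, then $A_g$ is its abelian variety. For a fundamental discriminant $D$, possibly $1$, $\chi_D$ is the associated character.

Whenever a prime $p$ is under discussion, we identify $\C$ with $\Qb$ by a field isomorphism. Homomorphisms between topological modules are continuous. The \emph{house} of an algebraic number is the largest absolute value of its conjugates.

\section{Multiplicities in Iwasawa modules}

This section contains the representation theory that we need. Modular forms do not appear in it.

\subsection{The multiplicity bound}

Let $G:=\PGL_2(\Z_p)$, let $G_r$ be the kernel of reduction modulo $p^r$ (with $G_0=G$) and let $T\subset G$ be the diagonal subgroup. Put $\Lambda:=\Z_p[\![G]\!]$ and $\Lambda_2:=\Z_p[\![G_2]\!]$. The group $G_2$ is uniform, so $\Lambda_2$ is a noetherian domain. A finitely generated left $\Lambda$-module is called \emph{torsion} if it is torsion over $\Lambda_2$.

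For even $k\ge2$, the group $\PGL_2$ acts on polynomials of degree at most $k-2$ by
\[ (P|g)(z):=\det(g)^{1-k/2}(cz+d)^{k-2}P(gz),\qquad g=\sm abcd. \]
Let $V_k$ be the dual representation over $\Qb$, so that $(gv)(P)=v(P|g)$. It is irreducible of dimension $k-1$.

\begin{theorem}\label{mult-thm}
Let $X$ be a finitely generated torsion $\Lambda$-module. There is a constant $C_X$ such that
\[ \dim\Hom_{G_r}(X,V_k)\le C_X\,p^{2r} \]
for all $r\ge0$ and all even $k\ge2$.
\end{theorem}

\subsection{A formal curve}

Let $\zeta_p$ be a primitive $p$-th root of unity and set $\pi:=\zeta_p-1$. The valuation of $\pi^{m-1}/m!$ is $(s(m)-1)/(p-1)$, where $s(m)$ is the sum of the digits of $m$ in base $p$. Hence $(\exp(\pi t)-1)/\pi$ has integral coefficients, and its reduction is an additive series
\[ \varphi(t)=t+c_1t^p+c_2t^{p^2}+\cdots\in\F_p[\![t]\!],\qquad c_1\ne0. \]

\begin{lemma}\label{curve-lemma}
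If $P\in\F_p[X_1,X_2,X_3]$ is homogeneous and non-zero, then there is $z\in\bar\F_p$ such that $P\bigl(\varphi(-z^2t),\varphi(-zt),\varphi(t)\bigr)\ne0$.
\end{lemma}

\begin{proof}
It is enough to prove non-vanishing in the domain $\F_p[z][\![t]\!]$, with $z$ an indeterminate, so we may assume that $P$ is irreducible. If the series is zero, then its coefficient of $t^{\deg P}$ gives $P(-z^2,-z,1)=0$. Thus $P$ is a scalar multiple of $X_2^2+X_1X_3$. But the coefficient of $t^{p+1}$ in $\varphi(zt)^2-\varphi(z^2t)\varphi(t)$ is $-c_1(z^p-z)^2\neq0$.
\end{proof}

\subsection{Proof of Theorem \ref{mult-thm}}

As a $\Lambda_2$-module, $X$ is a quotient of a finite sum of modules $\Lambda_2/\Lambda_2a$ with $a\ne0$. The spaces in the theorem increase with $r$. By Frobenius reciprocity, it therefore suffices to show that, for a fixed $a\neq0$ and all large $r$,
\begin{equation}\label{goal-eq}
\dim\ker\Bigl(a\ \Big|\ \Ind_{G_{r+2}}^{G_2}V_k\Bigr)\le m\,p^{2r}
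\end{equation}
with $m$ depending only on $a$. We may assume that $p\nmid a$.

Let $Z_1:=\sm0100$, $Z_2:=\sm1000$, $Z_3:=\sm0010$, and put $g_i:=\exp(p^2Z_i)$ and $b_i:=g_i-1$. The $g_i$ form an ordered basis of $G_2$, so $a=\sum_\alpha a_\alpha b^\alpha$ with $a_\alpha\in\Z_p$, where $b^\alpha:=b_1^{\alpha_1}b_2^{\alpha_2}b_3^{\alpha_3}$. Let $d$ be the least $|\alpha|$ with $p\nmid a_\alpha$ and let $P:=\sum_{|\alpha|=d}\bar a_\alpha X^\alpha$. Choose $z$ as in Lemma \ref{curve-lemma}, and let $m$ be the order in $t$ of the series in that lemma.

Put $q:=p^r$. Let $L/\Q_p$ be a finite extension containing $\pi$, an element $\varpi$ with $\varpi^q=\pi$ and an integer $\tilde z$ lifting $z^q$. Write $\cO$ for its ring of integers and $\F$ for its residue field. We take $r$ so large that $|\varpi|^d>|p|$ and $|\varpi|>|p|$.

\emph{Step 1: a Banach algebra.} Let $A$ be the completion of $\Lambda_2\otimes L$ for the norm in which the monomials $x^\alpha$ in $x_i:=b_i/\varpi$ are orthonormal. By \cite[Theorem 4.5]{ST}, $A$ is a Banach algebra and the reduction of its unit ball $A^\circ$ is the commutative polynomial ring $\F[X_1,X_2,X_3]$, where $X_i$ is the image of $x_i$. By the choice of $r$, the element $a/\varpi^d$ lies in $A^\circ$ and reduces to $P$.

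Since $\pi$ divides $\binom qj$ for $0<j<q$, the element $y_i:=(g_i^q-1)/\pi$ lies in $A^\circ$ and reduces to $X_i^q$. The products $x^\alpha y^\beta$ with $0\le\alpha_i<q$ are therefore an orthonormal basis of $A$. The $g_i^q$ form an ordered basis of $G_{r+2}$, so the closed span $A'$ of the $y^\beta$ is the closure of $L[G_{r+2}]$. In particular $A'$ is a subalgebra, and $A^\circ$ is a free right $A'^\circ$-module on the $x^\alpha$ with $0\le\alpha_i<q$.

\emph{Step 2: a lattice in $V_k$.} Let $V$ be the $L$-form of $V_k$. Put $u:=\sm10{\tilde z}1$ and $Z_i':=uZ_iu^{-1}$. The $Z_i'$ are an $\cO$-basis of $\mathfrak{pgl}_2(\cO)$, and the coefficients of $Z_3'$ in $Z_1,Z_2,Z_3$ are $-\tilde z^2,-\tilde z,1$. Let $\nu_1,\nu_2,\nu_3\in\F$ be their reductions.

Choose $v_0\neq0$ in $V$ with $Z_1'v_0=0$, and let $V^\circ$ be the lattice with basis
\[ v_j:=\bigl(p^{r+2}\pi^{-1}Z_3'\bigr)^jv_0,\qquad0\le j\le k-2. \]
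Then
\[ Z_1'v_j=p^{r+2}\pi^{-1}j(k-1-j)\,v_{j-1},\qquad Z_2'v_j=(k/2-1-j)\,v_j. \]
Identify $V^\circ\otimes\F$ with $\F[t]/(t^{k-1})$ by $v_j\mapsto t^j$. It follows that $p^{r+2}\pi^{-1}Z_i$ preserves $V^\circ$ and reduces to multiplication by $\nu_it$. As $g_i^q=\exp(p^{r+2}Z_i)$, the element $y_i$ preserves $V^\circ$ and reduces to multiplication by $\varphi(\nu_it)$. Hence the action of $G_{r+2}$ on $V$ extends continuously to $A'$, and $V^\circ$ is an $A'^\circ$-module.

\emph{Step 3: reduction.} The module $A^\circ\otimes_{A'^\circ}V^\circ$ is a lattice in $\Ind_{G_{r+2}}^{G_2}V$, with reduction
\[ Y:=\F[X_1,X_2,X_3]\otimes_{\F[X_1^q,X_2^q,X_3^q]}\F[t]/(t^{k-1}),\qquad X_i^q\longmapsto\varphi(\nu_it). \]
The kernel and the cokernel of $a$ have the same dimension, so the left-hand side of \eqref{goal-eq} is at most $\dim_\F Y/PY$.

Define power series $\psi_1,\psi_2$ by $\varphi(-z^2t)=\psi_1(\varphi(t))$ and $\varphi(-zt)=\psi_2(\varphi(t))$. Raising the coefficients in these identities to the $q$-th power shows that $(X_i-\psi_i(X_3))^q$ kills $Y$ for $i=1,2$. Moreover, $Y$ is cyclic, because $\varphi(t)$ generates the algebra $\F[t]/(t^{k-1})$. Thus $Y$ is a quotient of
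\[ \F[\![X_1,X_2,X_3]\!]\big/\bigl((X_1-\psi_1(X_3))^q,\ (X_2-\psi_2(X_3))^q\bigr). \]
This ring does not depend on $k$. It has a filtration with $q^2$ graded pieces isomorphic to $\F[\![X_3]\!]$, and on each piece $P$ acts by $P(\psi_1(X_3),\psi_2(X_3),X_3)$, which has order $m$. Therefore $\dim_\F Y/PY\le mq^2$, and \eqref{goal-eq} is proved. \qed

\subsection{Modules that are not torsion}

For a finitely generated $\Lambda$-module $X$, let $\mathcal S_k(X)\subset\Hom_G(X,V_k)$ be the span of the maps $x\mapsto\beta(x)v$ with $\beta\in\Hom_\Lambda(X,\Lambda)$ and $v\in V_k$. It is stable under $\End_\Lambda(X)$.

\begin{proposition}\label{positive-prop}
If $X$ is not torsion, then there is $c>0$ such that $\dim\mathcal S_k(X)\ge ck$ for all large even $k$.
\end{proposition}

\begin{proof}
We have $\Hom_\Lambda(X,\Lambda)\simeq\Hom_{\Lambda_2}(X,\Lambda_2)\ne0$, so $J:=\sum_\beta\beta(X)$ is a non-zero two-sided ideal. The group $G$ has no non-trivial finite normal subgroup. By \cite[Theorem A]{AB}, the ring $\F_p[\![G]\!]$ is therefore prime, and hence so is $\Lambda$. By Goldie's theorem $J$ contains a regular element, so $\Lambda/J$ is torsion.

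The subrepresentation $\{v\in V_k\mid Jv=0\}=\Hom_G(\Lambda/J,V_k)$ has bounded dimension by Theorem \ref{mult-thm}, so it vanishes for large $k$. Write $J=\beta_1(X)+\dots+\beta_h(X)$. For large $k$, the map $v\mapsto(\beta_i(\cdot)v)_i$ embeds $V_k$ into $\mathcal S_k(X)^h$.
\end{proof}

\section{Completed modular symbols}

From now on $p\nmid N$. In this section we place the modular symbols of all weights and all levels $Np^n$ in the dual of one $\Lambda$-module. The constructions are standard in the theory of completed cohomology.

\subsection{The module $M$ and the Hecke algebra}\label{M-subsec}

Let $\Gamma$ be the image of $\Gamma_0(N)$ in $G$ and let $\Delta$ be the group of degree $0$ divisors on $\mathbb P^1(\Q)$. We write $\{x,y\}:=(y)-(x)$. By Manin's trick $\Delta$ is finitely generated over $\Z[\Gamma]$, so
\[ M=M(N):=\Lambda\otimes_{\Z[\Gamma]}\Delta \]
is a finitely generated $\Lambda$-module. For a prime $\ell\nmid Np$, write $\Gamma\sm100\ell\Gamma=\coprod\Gamma\gamma_i$ and set $T_\ell(\mu\otimes\delta):=\sum\mu\gamma_i^{-1}\otimes\gamma_i\delta$. Let $\T$ be the closure of the $\Z_p$-algebra generated by these operators in $\End_\Lambda(M)$. It is a compact commutative ring.

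The same formula, applied to the matrices $\sm{-1}001$ and $\sm0{-1}N0$, defines involutions $\iota$ and $W$ of $M$. They commute with each other and with $\T$. If $N'\mid N$, then $\T$ also acts on the quotient $M(N')$ of $M$.

\subsection{Eigensymbols}\label{ES-subsec}

Put $\Gamma_r:=\Gamma\cap TG_r$. The substitution $z\mapsto z/p^r$ identifies this group with $\Gamma_0(Np^{2r})/\pm1$. Since $G=TG_r\Gamma$, we have
\[ \Hom_{TG_r}(M,V_k)=\Hom_{\Gamma_r}(\Delta,V_k). \]
A cusp form $h$ of weight $k$ on $\Gamma_r$ defines an element $\Phi_h$ of this space by $\Phi_h(\delta)(P):=\int_\delta h(z)P(z)\,dz$.

By the Eichler--Shimura isomorphism, the space is the direct sum of the following $\T$-submodules:
\begin{itemize}
\item the boundary symbols, whose dimension is at most the number of cusps;
\item for each $f\in\cN_k(Np^{2r})$, the \emph{$f$-part}, with basis $\Phi_h$, $\Phi_h\circ\iota$, where $h(z)=f(dz/p^r)$ and $d$ runs over the divisors of $Np^{2r}/N_f$.
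\end{itemize}
Choosing the $\gamma_i$ in $TG_r$, one sees that $\T$ acts on the $f$-part through a continuous homomorphism
\[ \lambda_f:\T\longrightarrow\Qb,\qquad\lambda_f(T_\ell)=\ell^{1-k/2}a_\ell(f). \]

\begin{lemma}\label{dimension-lemma}
If $r\ge1$ and $f\in\cN_k(Np^{2r})$, then the $\lambda_f$-eigenspace in $\Hom_{G_r}(M,V_k)$ has dimension at least $p^{r-1}(p-1)$.
\end{lemma}

\begin{proof}
The group $G/G_r$ acts on the eigenspace by $(g\Phi)(x):=g\Phi(g^{-1}x)$. Let $h(z):=f(z/p^r)$ and $\tau(j):=\sm1j01$. The restriction of $\sum_{j\bmod p^r}e^{-2\pi ij/p^r}\tau(-j)\Phi_h$ to $1\otimes\Delta$ is the modular symbol of the cusp form
\[ p^r\sum_{m\equiv1\ (p^r)}a_m(f)e^{2\pi imz/p^r}\neq0. \]
So a character of order $p^r$ of the unipotent subgroup occurs in the eigenspace. The torus $T$ permutes these characters transitively, hence they all occur.
\end{proof}

\subsection{Twisted winding elements}

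Let $\cD$ be the set of fundamental discriminants $D$ such that $\chi_D(\ell)=1$ for all primes $\ell\mid2Np$. Let $\cD^+$ and $\cD^-$ be its positive and negative parts, so that $1\in\cD^+$. For $D\in\cD^+$ set
\[ e_D:=\sum_{a\bmod D}\chi_D(a)\,\tau(-a/D)\otimes\{a/D,\infty\}\in M. \]
This does not depend on the choice of representatives, and $e_1=1\otimes\{0,\infty\}$. The polynomial $z^{k/2-1}$ is fixed by $T$. If $\Phi$ is a map with values in $V_k$, we write $\langle\Phi,x\rangle:=\Phi(x)(z^{k/2-1})$.

\begin{lemma}\label{period-lemma}
For every $\Phi$ in the $f$-part there is a constant $\kappa(\Phi)$ such that
\[ \langle\Phi,e_D\rangle=\kappa(\Phi)\sqrt D\,L(f\otimes\chi_D,k/2)\qquad\text{for all }D\in\cD^+. \]
Moreover, $\kappa(\Phi_h)=\kappa(\Phi_h\circ\iota)\ne0$ for $h(z)=f(dz/p^r)$.
\end{lemma}

\begin{proof}
Choose representatives $a=p^ra'$, so that $\tau(-a/D)\in G_r$. Since $\chi_D(p)=\chi_D(d)=1$ and the Gauss sum of $\chi_D$ is $\sqrt D$,
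\begin{align*}
\langle\Phi_h,e_D\rangle&=\sum_{a'}\chi_D(a')\int_0^{i\infty}f\Bigl(\frac{dz}{p^r}+\frac{da'}D\Bigr)z^{k/2-1}dz\\
&=\Bigl(\frac{ip^r}{2\pi d}\Bigr)^{k/2}(k/2-1)!\,\sqrt D\,L(f\otimes\chi_D,k/2).
\end{align*}
Finally, $\iota e_D=\sm{-1}001e_D$, so $\langle\Phi_h\circ\iota,e_D\rangle=\langle\Phi_h,e_D\rangle$.
\end{proof}

Fix a prime $\ell_0\nmid Np$ and put $\eta:=T_{\ell_0}-\ell_0-1$. By Deligne's bound, $\lambda_f(\eta)\ne0$ for every $f$.

\begin{lemma}\label{boundary-lemma}
The boundary symbols of weight $2$ on $\Gamma_r$ vanish on $\T\eta e_D$.
\end{lemma}

\begin{proof}
With representatives as in the previous proof, the cusps $a/D$ are $\Gamma_r$-equivalent to $0$. So the boundary of $e_D$ is a multiple of $(\infty)-(0)$, which is killed by $\eta$.
\end{proof}

The next lemma transfers information from weight $2$ to all weights.

\begin{lemma}\label{density-lemma}
Let $Y$ be $M$ or $\Lambda$. Suppose that $y\in Y$ is killed by $\Hom_{TG_r}(Y,\Qb)$ for every $r$. Then $\langle\Phi,y\rangle=0$ for every $k$ and every $\Phi\in\Hom_T(Y,V_k)$.
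\end{lemma}

\begin{proof}
The image of $y$ in the coinvariants $Y_{TG_r}$ is $\Z_p$-torsion. For $Y=\Lambda$ there is no torsion. For $Y=M$ the coinvariants are $\Delta_{\Gamma_r}\otimes\Z_p$, whose torsion comes from elliptic elements and is killed by $6$. Thus $6y$ vanishes in every $Y_{TG_r}$.

After scaling, $\langle\Phi,\cdot\rangle$ is a $T$-invariant map from $Y$ to the integers of a finite extension of $\Q_p$. By continuity, its reduction modulo any power of $p$ factors through some $Y_{TG_r}$. Hence it kills $6y$.
\end{proof}

\section{Heegner points over the Hecke algebra}

Here we construct an ideal of $\T$ that vanishes at all exceptional forms. For a cusp form $h$ of weight $2$ on $\Gamma_0(R)$, we write $\log_h:J_0(R)(\Qb)\to\Qb$ for the logarithm attached to the differential $\omega_h:=h(q)\,dq/q$.

\subsection{Logarithms on the ordinary locus}

We use $p$-adic modular forms in the sense of Serre and Katz, together with the $q$-expansion principle and the operator $\theta=q\,d/dq$, which raises weights by $2$ (\cite{Ser}, \cite[Chapter V]{Katz}).

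\begin{lemma}\label{log-lemma}
Let $p\nmid R$ and $n\ge1$. Let $h=\sum a_mq^m\in S_2(\Gamma_0(Rp^n))$ have coefficients in $\Z_p$, with $a_m=0$ whenever $p\mid m$. Then $H:=\sum a_mq^m/m$ is a $p$-adic modular function over $\Z_p$, of weight $0$ and level $\Gamma_0(R)$.

Let $x=(E,C,C')\in X_0(Rp^n)(\Qb)$, where $E$ has good ordinary reduction, $C$ has order $R$ and $C'$ is the canonical subgroup of order $p^n$. Then $\log_h(x-\infty)=H(E,C)$. In particular, this number is integral.
\end{lemma}

\begin{proof}
Evaluation at the canonical subgroup makes $h$ a $p$-adic modular form of weight $2$. The first claim follows because $H=\lim_j\theta^{(p-1)p^j-1}h$.

Consider the residue disc of the ordinary locus that contains $(E,C)$. The corresponding points $x$ reduce to one smooth point of the model of $X_0(Rp^n)$ over $\Z_p$ (\cite[Chapter 13]{KM}). By the N\'eron property, they map to one coset of the formal group of the Jacobian. So $\log_h(x-\infty)$ is an analytic function on the disc, with differential $\omega_h$. Comparing $q$-expansions gives $dH=\omega_h$. Therefore $c(x):=\log_h(x-\infty)-H(E,C)$ is constant on each residue disc.

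The correspondence $U_p$ sends $\infty$ to $p\cdot\infty$. It sends $x$ to the sum of the $p$ points $x'$ obtained by dividing $E$ by a non-canonical subgroup of order $p$, and these are again points of the above type. Since $U_p$ kills both $h$ and $H$, we get $\sum c(x')=0$. All the $x'$ lie in the same disc, that of the quotient of $\bar E$ by its \'etale subgroup of order $p$. So $c$ vanishes on that disc, and every disc of ordinary elliptic curves arises in this way.
\end{proof}

\subsection{Heegner elements}

Let $D_1\in\cD^+$ and $D_2\in\cD^-$ be coprime. Put $K:=\Q(\sqrt{D_1D_2})$ and let $\chi$ be the genus character of $K$ attached to this factorization. Every prime $\ell\mid Np$ splits in $K$. Choose a prime $\mathfrak l$ above each of them, the one above $p$ being determined by $K\subset\Qb$. Note that $\chi(\mathfrak l)=1$.

If $R$ is a product of primes dividing $Np$, put $\mathfrak r:=\prod\mathfrak l^{v_\ell(R)}$ and
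\[ x_\fa(R):=(\C/\fa,\ \mathfrak r^{-1}\fa/\fa)\in X_0(R),\qquad y(R):=\sum_{[\fa]\in\mathrm{Pic}(\cO_K)}\chi(\fa)\bigl(x_\fa(R)-\infty\bigr). \]
The point $y(R)\in J_0(R)$ is defined over $\Q(\sqrt{D_1},\sqrt{D_2})\subset\Q_p$. The points $x_\fa(R)$ are of the type considered in Lemma \ref{log-lemma}. If $dR'\mid R$, then the degeneracy map $z\mapsto dz$ translates $[\fa]$ by a class in the kernel of $\chi$, so it sends $y(R)$ to $y(R')$.

For $g\in\cN_2(Np^\infty)$, let $\mathcal E(g)$ be the product over $\ell\mid Np$ of the inverses of the Euler factors of $L(g,s)$ at $s=1$. It is non-zero.

\begin{proposition}\label{element-prop}
There is $\cL_{D_1,D_2}\in\T$ such that
\[ \lambda_g(\cL_{D_1,D_2})=\mathcal E(g)\log_gy(N_g)\qquad\text{for all }g\in\cN_2(Np^\infty). \]
\end{proposition}

\begin{proof}
As $\T$ is compact, it suffices to treat the forms in $\cN_2(Np^n)$ for a given $n$. Put $R:=N^3p^{n+2}$. The depleted form $g^\flat:=\sum_{(m,Np)=1}a_m(g)q^m$ has level $R$. It can be written as $\sum_dc_d\,g(dz)$ with $\sum_dc_d/d=\mathcal E(g)$. Hence
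\[ \log_{g^\flat}y(R)=\mathcal E(g)\log_gy(N_g). \]
The image $\T_n$ of $\T$ in $\prod_g\Qb$ is finite free over $\Z_p$, and $\T_n\otimes\Qb=\prod_g\Qb$. So we must check that every $\Z_p$-linear map $\psi=\sum\psi_g\lambda_g:\T_n\to\Z_p$ takes a value in $\Z_p$ on the vector $(\log_{g^\flat}y(R))_g$.

This value is $\log_hy(R)$, where $h:=\sum\psi_gg^\flat=\sum_{(m,Np)=1}\psi(T_m)q^m$ has coefficients in $\Z_p$. It lies in $\Q_p$ because $y(R)$ is $\Q_p$-rational, and it is integral by Lemma \ref{log-lemma}.
\end{proof}

We fix one such element for each pair $(D_1,D_2)$.

\subsection{An identity in all weights}\label{identity-subsec}

We need four known results. In them, $g$ is a newform of weight $2$ and $y_g$ is the $g$-component of $y(N_g)$ in $J_0(N_g)(\bar\Q)\otimes\R$.

\begin{itemize}
\item[(GZ)] By \cite[I, (6.3)]{GZ}, there is $c_g>0$, depending only on $g$, such that
\[ \sqrt{|D_1D_2|}\ \frac{d}{ds}\Bigl(L(g\otimes\chi_{D_1},s)L(g\otimes\chi_{D_2},s)\Bigr)\Big|_{s=1}=c_g\,\hat h(y_g). \]
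Here $\hat h$ is the N\'eron--Tate height normalized over $\Q$, which is positive definite.
\item[(KL)] If $\ran(g)\le1$, then $A_g(\Q)$ has rank $\ran(g)\dim A_g$ and $\Sha(A_g/\Q)$ is finite (\cite{GZ}, \cite{KL}).
\item[(BFH)] Let $f$ be a newform of any even weight and let $S$ be a finite set of primes containing those that divide $N_f$. For $j=0$ and for $j=1$ there is a quadratic field, of discriminant $D$ with sign $(-1)^j\varepsilon(f)$, such that all primes of $S$ split in it and $\ran(f\otimes\chi_D)=j$ (\cite[p.~543]{BFH}).
\item[(BSW)] If a point of $J_0(N_g)(\bar\Q)$ has non-torsion image in $A_g$, then $\log_g$ does not vanish on it. This is a case of \cite[Theorem 1.1]{BSW}, a consequence of the $p$-adic analytic subgroup theorem.
\end{itemize}

\begin{proposition}\label{identity-prop}
For every even $k\ge2$ and every $f\in\cN_k(Np^\infty)$,
\[ \lambda_f(\cL_{1,D_2})^2\,\sqrt{D_1}\,L(f\otimes\chi_{D_1},k/2)=\lambda_f(\cL_{D_1,D_2})^2\,L(f,k/2). \]
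\end{proposition}

\begin{proof}
Suppose first that $f=g$ has weight $2$. Twisting by $\chi_{D_1}$ preserves the root number and twisting by $\chi_{D_2}$ reverses it. If $\varepsilon(g)=-1$, then both $L$-values are zero. Assume that $\varepsilon(g)=1$, so that the derivative in (GZ) is $L(g\otimes\chi_{D_1},1)L'(g\otimes\chi_{D_2},1)$. If $L'(g\otimes\chi_{D_2},1)=0$, then $y_g=0$ for both pairs $(1,D_2)$ and $(D_1,D_2)$, and both sides vanish.

Otherwise, by (KL), the $\chi_{D_2}$-eigenspace in the $g$-component of $J_0(N_g)(\bar\Q)\otimes\R$ is a line $\R Q$. The point $y_g$ lies in the sum of the $\chi_{D_1}$- and $\chi_{D_2}$-eigenspaces. If $y_g\neq0$, then $L(g\otimes\chi_{D_1},1)\ne0$, and the first eigenspace is zero by (KL). In all cases, therefore, $y_g=t(D_1)Q$ with $t(D_1)\in\R$. Now
\[ \sqrt{D_1}\,L(g\otimes\chi_{D_1},1)=\frac{c_g\,\hat h(Q)\,t(D_1)^2}{\sqrt{|D_2|}\,L'(g\otimes\chi_{D_2},1)},\qquad\lambda_g(\cL_{D_1,D_2})=t(D_1)\,\mathcal E(g)\log_gQ. \]
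The same formulas hold with $1$ in place of $D_1$, and the identity in weight $2$ follows.

For the general case, consider
\[ y:=\eta\bigl(\cL_{1,D_2}^2\,e_{D_1}-\cL_{D_1,D_2}^2\,e_1\bigr)\in M. \]
By the weight $2$ case and Lemmas \ref{period-lemma} and \ref{boundary-lemma}, $y$ is killed by $\Hom_{TG_r}(M,\Qb)$ for all $r$. Lemma \ref{density-lemma} gives $\langle\Phi_h,y\rangle=0$ for $h(z)=f(z/p^r)$ with $r$ large. By Lemma \ref{period-lemma}, this is the desired identity multiplied by $\kappa(\Phi_h)\lambda_f(\eta)\ne0$.
\end{proof}

\subsection{The exceptional ideal}

Let $\fI\subset\T$ be the ideal generated by the elements $\cL_{1,D}$ with $D\in\cD^-$.

\begin{theorem}\label{ideal-thm}
If $f\in\cN_k(Np^\infty)$ is exceptional, then $\lambda_f(\fI)=0$. For $k=2$ the converse holds as well.
\end{theorem}

\begin{proof}
Let $k=2$. If $\ran(f)\ge2$, then $y_f=0$ for every pair $(1,D)$ by (GZ). If $\ran(f)\le1$, then (BFH) provides $D\in\cD^-$ with $\ran(f)+\ran(f\otimes\chi_D)=1$. For this $D$ we have $y_f\ne0$ by (GZ), and so $\lambda_f(\cL_{1,D})\ne0$ by (BSW).

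Let $k>2$, so that $\varepsilon(f)=1$ and $L(f,k/2)=0$. Given $D_2\in\cD^-$, (BFH) provides $D_1\in\cD^+$, prime to $D_2$, with $L(f\otimes\chi_{D_1},k/2)\ne0$. Proposition \ref{identity-prop} then forces $\lambda_f(\cL_{1,D_2})=0$.
\end{proof}

\section{The uniform bound}

In this section we prove Theorem A. The prime $p$ changes in the course of the argument, so we use a property that does not refer to it. Say that an integer $R\ge1$ is \emph{good} if the number of exceptional forms in $\cN_k(R)$ is bounded independently of $k$.

\subsection{Powers of $2$}

\begin{proposition}\label{two-prop}
No newform whose level is a power of $2$ is exceptional. In particular, $2^n$ is good for all $n\ge0$.
\end{proposition}

\begin{proof}
Take $p=2$ and $N=1$, so that $-7\in\cD^-$. By Theorem \ref{ideal-thm}, it is enough to show that $\lambda_f(\cL_{1,-7})$ is always a unit.

A semisimple two-dimensional representation of $\mathrm{Gal}(\bar\Q/\Q)$ over $\bar\F_2$ that is unramified outside $2$ is trivial (\cite{Tate}). So every $\lambda_f(T_\ell)$ lies in the maximal ideal of $\bar\Z_2$, and all the $\lambda_f$ have the same reduction. We may thus work with the weight $2$ newform $g$ of level $32$.

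Its coefficients $a_\ell(g)$ at odd primes are even integers. Hence $a_m(g)$, for odd $m$, is odd exactly when $m$ is a square. The function $H$ attached to $g^\flat$ in Lemma \ref{log-lemma} therefore satisfies
\[ H\equiv\sum_{m\ge1\text{ odd}}q^{m^2}\equiv q\prod_{m\ge1}(1-q^m)^{24}\equiv\frac1j\pmod2. \]
The field $\Q(\sqrt{-7})$ has class number $1$ and singular modulus $-3375$. By Lemma \ref{log-lemma} and the $q$-expansion principle, $\lambda_g(\cL_{1,-7})\equiv-1/3375\equiv1\pmod2$.
\end{proof}

\begin{remark}
In level $1$ this recovers the non-vanishing theorem of \cite{Jin}, whose proof uses forms of half-integral weight.
\end{remark}

\subsection{Adding a prime}

\begin{proposition}\label{torsion-prop}
If $N$ is good and $p\nmid N$, then $M/\fI M$ is a torsion $\Lambda$-module.
\end{proposition}

\begin{proof}
Suppose not. By Proposition \ref{positive-prop}, $\dim\Hom_G(M/\fI M,V_k)$ is unbounded. In the decomposition of \S\ref{ES-subsec} with $r=0$, each summand has bounded dimension. So the number of $f\in\cN_k(N)$ with $\lambda_f(\fI)=0$ is unbounded.

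Let $N'$ be the least divisor of $N$ for which the number of such forms of level exactly $N'$ is unbounded. Choose $s=\pm1$ so that this remains true for the forms with Fricke eigenvalue $s$. With $W$ the involution of $M(N')$, put
\[ X:=M(N')\big/(\fI,\ W-s,\ \iota-1)M(N'). \]
Each of these forms gives a non-zero element $\Phi_f^+:=\Phi_f+\Phi_f\circ\iota$ of $\Hom_G(X,V_k)$. By Theorem \ref{mult-thm}, $X$ is not torsion.

We claim that
\begin{equation}\label{claim-eq}
\langle\Phi,\eta e_1\rangle=0\qquad\text{for all $k$ and all }\Phi\in\mathcal S_k(X).
\end{equation}
Let $\beta\in\Hom_\Lambda(X,\Lambda)$ and $\psi\in\Hom_{TG_r}(\Lambda,\Qb)$. The pull-back of $\psi\circ\beta$ to $M$ is a weight $2$ symbol on $\Gamma_r$ that is killed by $\fI$. If its $g$-component is non-zero, then $\lambda_g(\fI)=0$, so $L(g,1)=0$ by the converse in Theorem \ref{ideal-thm}. Lemmas \ref{period-lemma} and \ref{boundary-lemma} now give $\psi(\beta(\eta e_1))=0$. Applying Lemma \ref{density-lemma} to $\beta(\eta e_1)\in\Lambda$ and to the maps $\mu\mapsto\mu v$ proves \eqref{claim-eq}.

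The space $\mathcal S_k(X)$ is $\T$-stable, and it has dimension at least $ck$ for large $k$ by Proposition \ref{positive-prop}. The boundary symbols contribute a bounded amount to this dimension. So do the newforms of level less than $N'$, by the minimality of $N'$. For $f$ of level $N'$, the $f$-part of $\Hom_G(X,V_k)$ is at most the line through $\Phi_f^+$.

Hence $\Phi_f^+\in\mathcal S_k(X)$ for at least $ck-O(1)$ newforms $f$ of level $N'$. By \eqref{claim-eq} and Lemma \ref{period-lemma}, they all satisfy $L(f,k/2)=0$. Their root number is $(-1)^{k/2}s$, so they are exceptional when $k$ lies in a suitable class modulo $4$. This contradicts the assumption that $N$ is good.
\end{proof}

\begin{theorem}\label{count-thm}
For every prime $p$ and every $N$ prime to $p$, there is $C$ such that $\cN_k(Np^n)$ contains at most $Cp^{n/2}$ exceptional forms, for all even $k\ge2$ and all $n\ge0$.
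\end{theorem}

\begin{proof}
Assume first that $N$ is good, so that $X:=M/\fI M$ is torsion. Let $r\ge1$ be minimal with $2r\ge n$. By Theorem \ref{ideal-thm} and Lemma \ref{dimension-lemma}, every exceptional $f\in\cN_k(Np^{2r})$ gives an eigenspace of dimension at least $p^{r-1}(p-1)$ in $\Hom_{G_r}(X,V_k)$. By strong multiplicity one, these eigenspaces are independent. Theorem \ref{mult-thm} then bounds the number of such $f$ by $2C_Xp^r$.

This proves the theorem when $N$ is good, and it shows that $Np^n$ is then good for all $n$. Starting from Proposition \ref{two-prop} and adding the odd primes one at a time, we conclude that every positive integer is good.
\end{proof}

\subsection{Galois orbits}

The following lemma is a weak form of a result of Brumer (\cite{Bru}).

\begin{lemma}\label{brumer-lemma}
There is $c=c(p)$ with the following property. If $p^n$ exactly divides $N_f$, then $\Q_f$ contains $\zeta+\zeta^{-1}$ for a root of unity $\zeta$ of order $p^m$ with $m\ge n/2-c$.
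\end{lemma}

\begin{proof}
We may assume that $n$ is large. Among the representations of $\PGL_2(\Q_p)$, the special ones and the non-dihedral supercuspidal ones have bounded conductor. So there is an extension $E/\Q_p$, of degree at most $2$, on whose inertia group the local parameter of $f$ is $\xi\oplus\xi^{-1}$. We view $\xi$ as a character of $\cO_E^\times$.

Let $p^m$ be the $p$-part of the order of $\xi$, and let $e$ be the ramification index of $E$. For large $i$, the $p$-th power map sends the $i$-th unit group of $E$ onto the $(i+e)$-th. So the conductor of $\xi$ is at most $em+O(1)$, and the conductor formula gives $n\le2m+O(1)$.

By local-global compatibility, the traces of the parameter on inertia lie in $\Q_f$. One of these traces is $\zeta+\zeta^{-1}$ with $\zeta$ of order $p^m$.
\end{proof}

\begin{theorem}\label{orbit-thm}
There is $C=C(N,p)$ such that, for all $k$ and $n$, the exceptional newforms of weight $k$ and level $Np^n$ form at most $C$ Galois orbits and satisfy $[\Q_f(\mu_{p^\infty}):\Q(\mu_{p^\infty})]\le C$.
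\end{theorem}

\begin{proof}
The orbit of $f$ has $[\Q_f:\Q]$ elements. By Lemma \ref{brumer-lemma}, there is $c'=c'(p)>0$ such that
\[ [\Q_f:\Q]\ge c'p^{n/2}\,[\Q_f(\mu_{p^\infty}):\Q(\mu_{p^\infty})]. \]
Sum over the exceptional orbits and compare with Theorem \ref{count-thm}.
\end{proof}

This completes the proof of Theorem A.

\begin{corollary}\label{bsd-coro}
For every $n$, all but at most $C(N,p)$ of the simple factors $A$ of the new part of $J_0(Np^n)$ satisfy $\rank A(\Q)=\ord_{s=1}L(A,s)\in\{0,\dim A\}$ and $\#\Sha(A/\Q)<\infty$.
\end{corollary}

\begin{proof}
Combine Theorem \ref{orbit-thm} for $k=2$ with (KL).
\end{proof}

\section{Analytic ranks and Shafarevich--Tate groups in Hida families}

In this last section $p$ is odd and $F_\infty:=\Q(\mu_{p^\infty})$. We deduce Theorem B from Theorems \ref{ideal-thm} and \ref{orbit-thm}.

\subsection{Self-dual twists}\label{hida-subsec}

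Let $\hf=\sum a_n(\hf)q^n\in\cR[\![q]\!]$ be a Hida family of tame level $N$ and trivial tame character. Here $\cR$ is a domain that is finite and flat over $\Z_p[\![1+p\Z_p]\!]=\Z_p[\![t-1]\!]$, where $t:=[\gamma]$ and $\gamma:=1+p$.

An arithmetic point $\wp:\cR\to\Qb$ of weight $k$ and wild character $\psi$ sends $t$ to $\psi(\gamma)\gamma^{k-2}$. We consider only even $k$, and we write $B(\wp)$ for the image of $B\in\cR$. Let $\omega$ be the Teichm\"uller character and put $\langle\ell\rangle:=\ell\,\omega(\ell)^{-1}$. There is an integer $i$, which we fix, such that every specialization $f_\wp$ has character $\psi\omega^{2i+2-k}$.

Let $f_\wp^\dagger\in\cN_k(Np^\infty)$ be the newform attached to the twist of $f_\wp$ by $\psi^{-1/2}\omega^{k/2-1-i}$. For $\ell\nmid Np$, the element
\[ A_\ell:=a_\ell(\hf)\,\omega(\ell)^{-i}\,[\langle\ell\rangle^{-1/2}]\in\cR \]
satisfies $A_\ell(\wp)=\lambda_{f^\dagger_\wp}(T_\ell)$. The compact ring $\cR$ embeds as a closed subring of $\prod_\wp\Qb$. Hence $T_\ell\mapsto A_\ell$ extends to a homomorphism $\lambda_{\hf}:\T\to\cR$.

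We replace $\cR$ by its normalization, and we embed the integral closure $\cO$ of $\Z_p$ in $\cR$ into $\Qb$. Every point is conjugate to an $\cO$-linear one, and we use only these. Then $\cR\otimes_\cO\Qb$ is a domain, and each of its non-zero elements vanishes at only finitely many points.

\subsection{Growth of Hecke fields}

Our aim is the following form of Hida's horizontal theorem (\cite{Hid}).

\begin{proposition}\label{growth-prop}
If $[\Q_{f^\dagger_\wp}F_\infty:F_\infty]$ is bounded on the points $\wp$ of weight $2$, then all these forms $f^\dagger_\wp$ have complex multiplication.
\end{proposition}

\begin{remark}
We give a proof that uses no finiteness statement for Weil numbers of bounded degree over $F_\infty$. Such statements need care, as the roots of $X^2-(\zeta+\zeta^{-1})X+\ell$ show. Sums of roots of unity were used in a related context by Stubley (\cite{Stu}).
\end{remark}

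Put $t_k:=t\gamma^{2-k}$, so that $t_k(\wp)\in\mu_{p^\infty}$ at the points of weight $k$.

\begin{lemma}\label{integral-lemma}
Let $B\in\cR$. Suppose that its values at the points of weight $k$ are algebraic integers of bounded house and of bounded degree over $F_\infty$. Then $B$ is integral over $\Z[t_k^s\mid s\in\Z_p]$.
\end{lemma}

\begin{proof}
Let $\zeta$ have order $p^n$ and write $\beta\in\Z[\zeta]$ as $\sum_{0\le j<p^{n-1}}\beta_j\zeta^j$ with $\beta_j\in\Z[\zeta_p]$. The mean of $|\beta|^2$ over all conjugates is the sum of the corresponding means for the $\beta_j$, and each non-zero $\beta_j$ contributes at least $1$. So an integer of $F_\infty$ with bounded house is a sum of boundedly many elements of $\pm\mu_{p^\infty}$.

Apply this to the minimal polynomials of the $B(\wp)$ over $F_\infty$. We obtain $R\in\Z[x_1,\dots,x_m][X]$, monic in $X$, such that $R(\boldsymbol\zeta_\wp;B(\wp))=0$ for infinitely many $\wp$ and suitable $\boldsymbol\zeta_\wp\in\mu_{p^\infty}^m$. The norm $\mathcal F\in\Z_p[\![t_k-1]\!][x_1,\dots,x_m]$ of $R(x_1,\dots,x_m;B)$ vanishes at the points $(t_k(\wp),\boldsymbol\zeta_\wp)$.

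By a theorem of Monsky (\cite[Theorem 2.6]{Mon}), the zeros of $\mathcal F$ in $\mu_{p^\infty}^{m+1}$ form a finite union of cosets of divisible subgroups. One of these cosets has infinite first projection. It follows that
\[ \mathcal F(\xi_0y^{s_0},\dots,\xi_my^{s_m})=0 \]
as a power series in $y-1$, for some $\xi_j\in\mu_{p^\infty}$ and $s_j\in\Z_p$ with $s_0\ne0$.

Under the embedding $t_k\mapsto\xi_0y^{s_0}$, some power of each $\xi_jy^{s_j}$ is of the form $t_k^s$. So a conjugate of $B$ over $\Z_p[\![t_k-1]\!]$ is integral over $\Z[t_k^s\mid s\in\Z_p]$, and then so is $B$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{growth-prop}]
The series $t^s$, for $s\in\Z_p$, are linearly independent over $\Qb$. They span a normal domain $\mathscr E$, which is a directed union of Laurent polynomial rings. By Lemma \ref{integral-lemma} and the Ramanujan bound, $A_\ell$ is integral over $\mathscr E$. For each even $k$, write its minimal polynomial over $\mathscr E$ as
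\[ \sum_{j,s}r^{(k)}_{\ell,j,s}\,t_k^s\,X^j,\qquad\text{so that}\quad r^{(k)}_{\ell,j,s}=\gamma^{(k-2)s}\,r^{(2)}_{\ell,j,s}. \]
Let $\Sigma_\ell$ be the finite set of exponents $s$ that occur. We will use the following observation.

\smallskip
$(*)$ \emph{Let $\sigma\in\Aut(\Qb)$ act on $\mu_{p^\infty}$ by $\zeta\mapsto\zeta^{\pm1}$ and fix $A_\ell(\wp)$ for infinitely many $\wp$ of weight $k$. Then $\sigma\bigl(r^{(k)}_{\ell,j,s}\bigr)=r^{(k)}_{\ell,j,\pm s}$.}
\smallskip

Indeed, $\sum\sigma\bigl(r^{(k)}_{\ell,j,s}\bigr)t_k^{\pm s}A_\ell^j$ vanishes at infinitely many points, so it is zero, and the minimal polynomial is unique.

\emph{Step 1: the degrees are bounded in every weight.} The image of $\T$ in $\prod_f\Qb$ has finitely many maximal ideals and carries a two-dimensional determinant of the Galois group of $\Q$ unramified outside $Np$. So it is noetherian (\cite[Proposition 3.7]{Che}), and it is topologically generated by finitely many $T_\ell$. An automorphism of $\C$ that fixes these finitely many eigenvalues of $f$ fixes $f$, so they generate $\Q_f$.

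Fix $k$. For each of these $\ell$, the algebraic numbers $A_\ell(\wp)$ have bounded degree over a fixed finitely generated extension of $F_\infty$, hence over $F_\infty$. Thus $[\Q_{f_\wp^\dagger}F_\infty:F_\infty]\le d_k$ for some $d_k$ and all $\wp$ of weight $k$.

\emph{Step 2: a number field.} Take $d_k+1$ automorphisms of $\Qb$ over $F_\infty$. Two of them agree on $\Q_{f_\wp^\dagger}$ for infinitely many $\wp$ of weight $k$. By $(*)$, these two agree on $r^{(k)}_{\ell,j,s}$ for all $\ell,j,s$. So all these coefficients together generate an extension of $F_\infty$ of degree at most $d_k$.

Comparing $k=2$ and $k=4$, we see that the numbers $c_s:=\gamma^{2s}$, for $s\in\bigcup_\ell\Sigma_\ell$, lie in a finite extension of $F_\infty$. They also lie in $\Q_p$, which is linearly disjoint from $F_\infty$ over $\Q$. Hence they all lie in one finite Galois extension $F$ of $\Q$.

\emph{Step 3: the $c_s$ are $\ell$-units of absolute value $1$.} The $A_\ell(\wp)$ are totally real, so $(*)$ applies to every conjugate $\sigma$ of complex conjugation. It gives $\Sigma_\ell=-\Sigma_\ell$ and $\sigma(c_s)=c_s^{-1}$.

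By Step 1 and Deligne's bound, Lemma \ref{integral-lemma} applies to $\ell^{k/2-1}A_\ell$ in each weight $k$. So $r^{(k)}_{\ell,j,s}=c_s^{k/2-1}r^{(2)}_{\ell,j,s}$ is integral over $\Z[1/\ell]$ for every $k$. Therefore $c_s$ is integral over $\Z[1/\ell]$ for $s\in\Sigma_\ell$, and so is $c_s^{-1}=c_{-s}$.

\emph{Step 4: conclusion.} Let $\ell$ be unramified in $F$, with Frobenius class that of complex conjugation, and let $s\in\Sigma_\ell$. Every prime of $F$ above $\ell$ is fixed by an automorphism that inverts $c_s$, so $c_s$ is a unit there too. By Kronecker's theorem $c_s$ is a root of unity. As $c_s\in1+p\Z_p$, we get $s=0$. Thus $A_\ell$ is constant for a set of primes $\ell$ of positive density.

Let $g$ and $g'$ be the self-dual twists of members of weights $2$ and $4$. After a Tate twist, their $p$-adic Galois representations have equal traces at these primes. If $g$ has no complex multiplication, then the image of its representation has connected Zariski closure. In that situation, equality of traces on a set of positive density implies that the two representations agree on an open subgroup (\cite[Theorem 2]{Raj}). This is impossible, because their Hodge--Tate weights differ.
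\end{proof}

\subsection{Greenberg's conjecture}

\begin{theorem}\label{hida-thm}
The form $f^\dagger_\wp$ is exceptional for only finitely many $\wp$.
\end{theorem}

\begin{proof}
Suppose not. By Theorem \ref{ideal-thm}, every element of $\lambda_{\hf}(\fI)$ vanishes at infinitely many points, so $\lambda_{\hf}(\fI)=0$. By the converse in that theorem, all the forms $f_\wp^\dagger$ of weight $2$ are exceptional. There are infinitely many of them, since their conductors at $p$ are unbounded. By Theorem \ref{orbit-thm} and Proposition \ref{growth-prop}, they all have complex multiplication.

Only finitely many imaginary quadratic fields can occur. For each of these fields, the forms in question come from the twists of one self-dual Hecke character of type $(1,0)$ by finite order anticyclotomic characters unramified outside $Np$. All but finitely many such twists have analytic rank at most $1$, by Rohrlich's theorem (\cite{Roh}) as extended to all imaginary quadratic fields in \cite[Theorem 1]{Jia}. This is a contradiction.
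\end{proof}

In part (1) of the next statement, the algebraic rank and the Shafarevich--Tate group are those of \cite{Vig}. The former is the rank of the image of the $p$-adic Abel--Jacobi map. The latter is the quotient of the discrete Bloch--Kato Selmer group by this image tensored with $\Q_p/\Z_p$.

\begin{corollary}\label{sha-coro}
For all but finitely many $\wp$, the following hold for $g:=f_\wp^\dagger$.
\begin{enumerate}
\item If $\varepsilon(g)=1$, then $g$ has algebraic rank $0$ and finite $p$-primary Shafarevich--Tate group over $\Q$.
\item If $g$ has weight $2$, then $A_g(\Q)$ has rank $\frac{1-\varepsilon(g)}2\dim A_g$ and $\Sha(A_g/\Q)$ is finite.
\end{enumerate}
\end{corollary}

\begin{proof}
If $L(g,k/2)\ne0$, then the Selmer group is finite by \cite[Theorem 14.2]{Kato}. Together with Theorem \ref{hida-thm}, this gives (1). Part (2) follows from Theorem \ref{hida-thm} and (KL).
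\end{proof}

\end{document}
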